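\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Risk-Sensitive Control in Random Media and the Necessity of Convexity for Viscous Homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
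\maketitle

\begin{abstract}
We consider viscous Hamilton--Jacobi equations with Hamiltonian $G(p)+V(x,\omega)$ in dimension at least two, where $G$ has superlinear power growth and $V$ is stationary and ergodic. Homogenization is known when $G$ is convex. It has been an open question whether quasiconvexity suffices, as it does for first order equations. We prove that for \emph{every} nonconvex $G$, and every nonzero constant diffusion matrix, there is a smooth bounded stationary ergodic potential for which homogenization fails. Convexity is therefore necessary and sufficient for homogenization in all potentials. As a consequence, a risk-sensitive control problem for Brownian motion has a growth rate in every random potential exactly when its logarithmic transform is an ordinary control problem rather than a game.
\end{abstract}

\section{Introduction}

\subsection{Motivation and Background}

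The subject of this paper is the large scale behavior of viscous Hamilton--Jacobi equations in a random potential. We begin with the control problem that suggests the result.

A particle performs Brownian motion in $\R^d$ and accumulates cost at a rate $V(x,\omega)$, where $V$ is a stationary random field. A controller who knows $V$ may add a drift $a$ at a price $C(a)$ per unit time. The criterion is risk-sensitive, and the optimal cost over a horizon $t$ is
\begin{equation}\label{eq:W}
W_p(t,x):=\inf_{a}\E\left[\exp\left(p\cdot X_t+\int_0^t\big[V(X_s,\omega)+C(a_s)\big]\,ds\right)\right],
\end{equation}
where $X$ is the controlled path from $x$, and $p\in\R^d$ specifies a linear terminal cost. One would like to know whether $t^{-1}\log W_p(t,0)$ has a limit. The function $u=\log W_p$ solves an equation of the form
\begin{equation}\label{eq:intro}
\partial_tu=\tfrac12\Delta u+G(Du)+V(x,\omega),
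\end{equation}
so this is a question of homogenization.

The logarithm of a risk-sensitive value is in general the value of a game, in which an opponent changes the dynamics and pays relative entropy. For systems of controlled jump processes, Dupuis, Laschos and Ramanan \cite{DLR} found a convexity condition on the cost, which is also essentially necessary, under which the two optimizations can be exchanged. The game then reduces to an ordinary control problem with a new cost, and they use this reduction to obtain a scaling limit. We carry their criterion over to random media. For \eqref{eq:W} it takes the form that $C(a)-|a|^2/2$ is convex, or equivalently that $G$ is convex. We show that this criterion is exactly the dividing line for the existence of the limit.

There are two results. The main one, Theorem \ref{thm:main}, applies to any $G$ of superlinear power growth, whether or not it comes from \eqref{eq:W}. If $d\ge2$ and $G$ is not convex, then there is a smooth bounded stationary ergodic $V$ for which \eqref{eq:intro} does not homogenize. The Laplacian may be replaced by any nonzero diffusion with constant coefficients, even one of rank one. In particular, the question whether viscous equations with quasiconvex Hamiltonians homogenize has a negative answer. The second result, Corollary \ref{cor:risk}, says that \eqref{eq:W} has a growth rate in every medium if and only if the game reduces to a control problem.

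\begin{example}\label{ex:intro}
Let $d\ge2$, and consider
\[
(|p|^2-1)^3,\qquad (|p|^2-1)^2,\qquad \tfrac12|p|^2-c|p|\quad(c>0).
\]
The first function is quasiconvex, since its nonempty sublevel sets are balls. Without viscosity, the first two homogenize in every bounded Lipschitz stationary ergodic potential \cite{AS,ATY}. The third arises from \eqref{eq:W} when drifts of size at most $c$ are free and all others are forbidden. This is the model studied for $d=1$ in \cite{KYZ}. For each of the three, Theorem \ref{thm:main} gives a potential such that, for the solution of \eqref{eq:intro} with zero initial data, $u(t,0)/t$ does not converge, even in law.
\end{example}

\begin{remark}
The potential that we construct is the sum of a periodic function of large amplitude and a mixing field with long range dependence. We make no claim about potentials of small amplitude or with a finite range of dependence.
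\end{remark}

\subsection{Related literature and remarks}

For first order equations in stationary ergodic media, homogenization was proved for convex Hamiltonians in \cite{RT,Sou}, and for quasiconvex ones by Armstrong and Souganidis \cite{AS}. For viscous equations the convex case is due to Lions and Souganidis \cite{LS} and to Kosygina, Rezakhanlou and Varadhan \cite{KRV}; see also \cite{AT}. To our knowledge, the viscous analogue of \cite{AS} has remained open in every dimension $d\ge2$. We refer to \cite{KY1} for a discussion of quasiconvexity in the viscous setting.

In one dimension convexity is not needed. Problems of the type \eqref{eq:W} were treated in \cite{YZ,KYZ}, and general nondegenerate equations in \cite{Dav,KY2}. The restriction to $d\ge2$ in our theorem is thus essential. In higher dimensions there are positive results for nonconvex viscous equations that combine structural conditions with a finite range of dependence \cite{AC} or with rotational invariance of the law \cite{CS}.

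The first counterexample to stochastic homogenization is due to Ziliotto \cite{Zil}. Feldman and Souganidis \cite{FS} extended it to first order Hamiltonians with a strict saddle point, and Feldman, Fermanian and Ziliotto \cite{FFZ} gave a viscous example. These constructions rely on a saddle of the Hamiltonian, which quasiconvexity excludes. The other closely related work is that of Kosygina and Yilmaz \cite{KY1}. They found quasiconvex $G$ and periodic $V$ for which the viscous effective Hamiltonian is not quasiconvex, which makes a failure of homogenization plausible. Corollary \ref{cor:periodic} extends their conclusion to every nonconvex $G$ in our class.

Several ingredients below are borrowed. Section \ref{sec:equiv} adapts the argument of \cite{DLR} to diffusions, using the classical logarithmic transformation \cite{FlSo} and a duality that goes back to Moreau \cite{Mor}. The plates of Section \ref{sec:random} and the ridge shaped barriers of Section \ref{sec:bounds} are a variant of the construction in \cite{Zil,FS,FFZ}. We also use perturbed test functions \cite{Ev} and the standard lamination of gradients \cite{KP}. The new step is in Section \ref{sec:periodic}: in the presence of noise, a periodic potential can replace $G$ by an arbitrary average of its translates, and every nonconvex $G$ has such an average with a nondegenerate saddle.

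\subsection{Notation}

We write $B_r$ for the closed ball of radius $r$ about the origin, $|S|$ for the Lebesgue measure of a set $S$, and $Q=(0,1)^d$. The spatial gradient is $D$, the Legendre transform of $f$ is $f^*$, and its Lipschitz constant is $\Lip(f)$. A function is quasiconvex if its sublevel sets are convex. We fix a smooth even probability density $\rho$ supported in $B_1$.

For a finite positive measure $\mu$ with compact support, and for a smooth $\Z^d$-periodic function $w$, we set
\begin{equation}\label{eq:averages}
G^\mu(p):=\int G(p+q)\,\mu(dq),\qquad G_w(p):=\int_Q G(p+Dw(y))\,dy.
\end{equation}

\section{Model Description}

\subsection{The viscous equation}

Let $A$ be a constant symmetric nonnegative definite matrix, and put $\cL f:=\frac12\tr(AD^2f)$. The following growth condition is in force throughout.

\begin{assumption}\label{as:G}
There are $m>1$ and $0<c_0\le c_1$ such that for all $p,q\in\R^d$,
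\[
c_0|p|^m-c_1\le G(p)\le c_1(1+|p|^m),\qquad |G(p)-G(q)|\le c_1(1+|p|+|q|)^{m-1}|p-q|.
\]
\end{assumption}

A \emph{medium} is a random field $V(x,\omega)=V(0,\tau_x\omega)$, where $(\tau_x)_{x\in\R^d}$ is an ergodic measure preserving action on a probability space, such that $|V|$ and $\Lip(V)$ are bounded by a deterministic constant. It is \emph{smooth} if its derivatives of each order also have deterministic bounds. For $\eps>0$ and Lipschitz $g$ we consider
\begin{equation}\label{eq:HJ}
\partial_tu^\eps=\eps\cL u^\eps+G(Du^\eps)+V(x/\eps,\omega),\qquad u^\eps(0,\cdot)=g.
\end{equation}

Solutions are viscosity solutions, taken in the class of continuous functions that are Lipschitz in $x$ uniformly on bounded time intervals. Existence and the comparison principle hold in this class. For globally Lipschitz $G$ this is standard \cite{CIL,GGIS}, and comparison with translates gives $|Du^\eps(t,\cdot)|\le\Lip(g)+t\Lip(V)/\eps$. This bound does not involve $G$, so the general case follows by modifying $G$ outside a large ball. When $A=I$, parabolic regularity shows that the solution is classical for $t>0$.

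The function $\eps^{-1}u^\eps(\eps t,\eps x)$ solves
\begin{equation}\label{eq:unit}
\partial_tu=\cN u,\qquad\text{where }\ \cN f:=\cL f+G(Df)+V,
\end{equation}
with initial datum $\eps^{-1}g(\eps x)$.

\begin{definition}
The equation \emph{homogenizes} in the medium $V$ if there is a continuous deterministic function $\bar H$ such that, almost surely, for every bounded Lipschitz $g$, the functions $u^\eps$ converge locally uniformly as $\eps\to0$ to the solution of $\partial_t\bar u=\bar H(D\bar u)$ with $\bar u(0,\cdot)=g$.
\end{definition}

\subsection{The control problems}

For the control problems we take $A=I$ and fix $\omega$. A control is a bounded progressively measurable process $a$, defined on some filtered probability space that carries a Brownian motion $\beta$. The controlled path is $X_s=x+\int_0^sa_r\,dr+\beta_s$, and $\E$ denotes expectation on that space. This completes the definition \eqref{eq:W}.

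\begin{assumption}\label{as:C}
The function $C:\R^d\to[0,\infty]$ is convex and lower semicontinuous, $C(0)=0$, and $C(a)\ge\kappa|a|^2/2-c$ for some $\kappa>1$ and $c<\infty$.
\end{assumption}

Changing the drift from $a$ to $q$ costs relative entropy $|q-a|^2/2$ per unit time. In analogy with \cite{DLR}, we therefore introduce
\[
F(q):=\sup_{a}\left[\tfrac12|q-a|^2-C(a)\right]
\]
and the problem with additive criterion
\[
J_p(t,x):=\sup_q\E\left[p\cdot X_t+\int_0^t\big[V(X_s,\omega)-F(q_s)\big]\,ds\right],
\]
in which $X$ is driven by the control $q$.

\section{Equivalence of the control problems}\label{sec:equiv}

Here we determine when $\log W_p$ is governed by a control problem. This identifies the condition whose necessity is proved in the rest of the paper.

\subsection{The cost function}

Let $\Phi_\xi(a,q):=q\cdot\xi-\frac12|q-a|^2+C(a)$. The Hamiltonian of the game is
\begin{equation}\label{eq:GC}
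G_C(\xi):=\inf_a\sup_q\Phi_\xi(a,q)=\tfrac12|\xi|^2+\inf_a\,[a\cdot\xi+C(a)]=\tfrac12|\xi|^2-C^*(-\xi).
\end{equation}
The function $C^*$ is convex and $0\le C^*(\xi)\le|\xi|^2/(2\kappa)+c$. Hence $G_C$ satisfies Assumption \ref{as:G} with $m=2$.

\begin{lemma}\label{lem:isaacs}
Under Assumption \ref{as:C} we have $F=G_C^*$, and the following are equivalent.
\begin{enumerate}
\item Isaacs' condition holds: $\inf_a\sup_q\Phi_\xi=\sup_q\inf_a\Phi_\xi$ for every $\xi$.
\item $G_C$ is convex.
\item $a\mapsto C(a)-|a|^2/2$ is convex.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{ap:ham}.

\subsection{The value functions}

\begin{theorem}\label{thm:equiv}
Under Assumption \ref{as:C}, $\log W_p$ is the solution of \eqref{eq:unit} with $A=I$, $G=G_C$ and initial datum $p\cdot x$. If Isaacs' condition holds, then $\log W_p=J_p$.
\end{theorem}

\begin{proof}
Let $u$ be that solution. Given a control $a$, set $\xi_s=Du(t-s,X_s)$, which is a bounded process. By It\^o's formula,
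\begin{equation}\label{eq:ito}
p\cdot X_t+\int_0^tV(X_s)\,ds=u(t,x)+\int_0^t\big[a_s\cdot\xi_s-G_C(\xi_s)\big]\,ds+\int_0^t\xi_s\cdot d\beta_s.
\end{equation}
By \eqref{eq:GC}, $a\cdot\xi+C(a)-G_C(\xi)\ge-|\xi|^2/2$. Thus the exponential in \eqref{eq:W} is at least $e^{u(t,x)}$ times an exponential martingale of mean one, and $W_p\ge e^u$.

Equality holds if $a_s$ is the minimizer of least norm in \eqref{eq:GC} at $\xi=\xi_s$. This is a bounded Borel feedback, so the corresponding path exists by Girsanov's theorem. Hence $W_p=e^u$.

Under Isaacs' condition $G_C=F^*$. Then $q\cdot\xi-G_C(\xi)\le F(q)$, with equality when $q$ is a subgradient of $G_C$ at $\xi$. Write \eqref{eq:ito} for a control $q$, subtract $\int_0^tF(q_s)\,ds$ and take expectations. This gives $J_p\le u$, and the subgradient of least norm is a bounded feedback that gives equality.
\end{proof}

\section{Discussion regarding homogenization}

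When the equation is that of a control problem, the limit is known to exist. The following result is due to \cite{LS,KRV}. In the form stated here it is contained in \cite[Theorem 1]{AT}, applied to $-u^\eps$.

\begin{theorem}\label{thm:convex}
If $G$ is convex and satisfies Assumption \ref{as:G}, then \eqref{eq:HJ} homogenizes in every medium.
\end{theorem}

Before stating the converse, we explain why no weaker condition should suffice. Adding a constant drift to the dynamics adds a linear function to $G$. This has no effect on Isaacs' condition, but it can destroy quasiconvexity, because it can turn any point into a critical point. If the medium is able to imitate a drift, then only convexity can survive.

With noise, the medium can do this. Suppose that $V(x)=-\delta^{-1}(\cL w)(x/\delta)$ with $w$ periodic, and write $u=v+\delta w(x/\delta)$. For \eqref{eq:W}, this amounts to multiplying the value by a periodic weight. Then
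\[
\partial_tv=\cL v+G\big(Dv+Dw(x/\delta)\big).
\]
For small $\delta$ the diffusion averages the last term, and $G$ is in effect replaced by the function $G_w$ of \eqref{eq:averages}. If $Dw$ is very large on a very small set, that set contributes an almost affine function to $G_w$.

For even $G$ the mechanism is simpler. Take $G(p)=(|p|^2-1)^3$, and let $Dw$ take the values $\pm q$ equally often, where $|q|^2=1/2$. The average $\frac12[G(p+q)+G(p-q)]$ has a critical point at $0$. Its Hessian there has the eigenvalue $-9/2$ along $q$ and the eigenvalue $3/2$ on $q^\perp$. A saddle has appeared, although $G$ has none.

The main theorem is the following.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $A\ne0$. Suppose that $G$ satisfies Assumption \ref{as:G} and is not convex. Then there are a smooth medium $V$, a nonempty open set $\cO\subset\R^d$, a number $\eta>0$ and a deterministic sequence $\eps_k\to0$ such that the following holds almost surely. If $p\in\cO$, and $g$ is Lipschitz and equal to $p\cdot x$ near the origin, then
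\begin{equation}\label{eq:main}
\liminf_{k\to\infty}\,(-1)^ku^{\eps_k}(t,0)\ge\eta t\qquad\text{for all }0<t<t_0,
\end{equation}
where $t_0=t_0(g)>0$ is deterministic, and $t_0=\infty$ if $g$ is linear. If $G$ is even, one can arrange that $0\in\cO$.
\end{theorem}

Since the $\eps_k$ are deterministic, \eqref{eq:main} excludes convergence in law as well as almost sure convergence. The datum $g$ may be bounded. Together with Theorem \ref{thm:convex} this gives a characterization.

\begin{corollary}\label{cor:iff}
Let $d\ge2$ and $A\neq0$, and let $G$ satisfy Assumption \ref{as:G}. Then \eqref{eq:HJ} homogenizes in every medium if and only if $G$ is convex.
\end{corollary}

\begin{corollary}\label{cor:risk}
Let $d\ge2$, and let $C$ satisfy Assumption \ref{as:C}. The limit of $t^{-1}\log W_p(t,0)$ as $t\to\infty$ exists almost surely, for every medium and every $p$, if and only if $C(a)-|a|^2/2$ is convex.
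\end{corollary}

\begin{proof}
By Theorem \ref{thm:equiv}, $t^{-1}\log W_p(t,0)=u^{1/t}(1,0)$, where $G=G_C$ and $g(x)=p\cdot x$. By Lemma \ref{lem:isaacs}, the condition on $C$ means that $G_C$ is convex. If it holds, apply Theorem \ref{thm:convex} to $u^\eps-p\cdot x$, which solves \eqref{eq:HJ} with Hamiltonian $G_C(p+\cdot)$ and zero datum. If it fails, apply Theorem \ref{thm:main}.
\end{proof}

The proof of Theorem \ref{thm:main} takes up the next three sections. In Section \ref{sec:periodic} a periodic potential creates a saddle. In Section \ref{sec:random} we construct a random field that favors the two players of the game at alternate scales. Section \ref{sec:bounds} combines the two.

\section{The periodic part of the medium}\label{sec:periodic}

In this section $d\ge1$, $A\ne0$, and $G$ is not convex. The hypotheses and the conclusion of Theorem \ref{thm:main} are unaffected by a rotation of coordinates. We may therefore assume that some vector $e$ in the range of $A$ has rationally independent coordinates. If $j\cdot Aj=0$, then $Aj=0$ and so $j\cdot e=0$. Consequently
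\begin{equation}\label{eq:irr}
j\cdot Aj>0\qquad\text{for all }j\in\Z^d\setminus\{0\}.
\end{equation}

\subsection{Averages with a saddle}

We need three lemmas. The first provides a suitable Hessian, and is proved in Appendix \ref{ap:ham}.

\begin{lemma}\label{lem:hessian}
There is a finite positive measure $\mu$ with compact support such that $G^\mu$ is smooth and $D^2G^\mu(0)$ is invertible with a negative eigenvalue. If $d\ge2$, it can be chosen so that $D^2G^\mu(0)$ also has a positive eigenvalue.
\end{lemma}

The second shows that distant translates of $G$ can imitate any drift.

\begin{lemma}\label{lem:drift}
Let $b\in\R^d$. There are finite positive measures $\mu_R$, $R\ge1$, with compact support, such that $G^{\mu_R}$ is smooth, $DG^{\mu_R}(0)=b$, and $D^2G^{\mu_R}(0)\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Set
\[
\Gamma_R(z):=\int R^{-m}G(Ry)\,\rho(y-z)\,dy.
\]
By Assumption \ref{as:G}, $|R^{-m}G(Ry)|\le c_1(1+|y|^m)$. Differentiating $\rho$, we see that $D^2\Gamma_R$ is bounded on compact sets, uniformly in $R\ge1$. Moreover,
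\[
\Gamma_R(z)\ge c_0\big((|z|-1)^+\big)^m-c_1,\qquad \Gamma_R(0)\le2c_1.
\]
Since $m>1$, the function $\Gamma_R(z)-b\cdot z$ has a minimizer $z_R$, which is bounded uniformly in $R$. It satisfies $D\Gamma_R(z_R)=b$.

Let $\mu_R$ be $R^{1-m}$ times the image of $\rho(y)\,dy$ under the map $y\mapsto R(z_R+y)$. Then
\[
G^{\mu_R}(p)=R\,\Gamma_R(z_R+p/R).
\]
At $p=0$ the gradient is $b$ and the Hessian is $R^{-1}D^2\Gamma_R(z_R)$, which tends to zero.
\end{proof}

The third says that the gradient of a scalar function can have any distribution. It is well known \cite{KP}, and a short proof is included in Appendix \ref{ap:lam}.

\begin{lemma}\label{lem:lam}
Let $\nu=\sum_{i=1}^n\theta_i\delta_{q_i}$ be a probability measure with distinct atoms and mean $\bar q$. There is $M_\nu<\infty$ such that for every $\gamma\in(0,1)$ some $w\in C_c^\infty(Q)$ satisfies $|Dw|\le M_\nu$ and
\[
\big|\{y\in Q:\bar q+Dw(y)=q_i\}\big|\ge(1-\gamma)\theta_i,\qquad i=1,\dots,n.
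\]
\end{lemma}

Combining the three lemmas gives the saddle.

\begin{theorem}\label{thm:saddle}
There are a smooth $\Z^d$-periodic function $w$, a nonempty bounded open set $\cO$, an orthogonal decomposition $\R^d=E^{+1}\oplus E^{-1}$, and numbers $h\in\R$ and $r,\eta>0$, such that for $p\in\cO$, $\sigma=\pm1$ and $\xi\in E^\sigma$,
\begin{equation}\label{eq:saddle}
\sigma\big(G_w(p+\xi)-h\big)\ge
\begin{cases}
-\eta&\text{if }|\xi|\le r,\\
5\eta&\text{if }|\xi|=r.
\end{cases}
\end{equation}
Here $E^{-1}\ne\{0\}$, and also $E^{+1}\ne\{0\}$ if $d\ge2$. If $G$ is even, one can arrange that $0\in\cO$.
\end{theorem}

\begin{proof}
Take $\mu$ from Lemma \ref{lem:hessian}, and take $\mu_R$ from Lemma \ref{lem:drift} with $b=-DG^\mu(0)$. Let $\nu_0$ be $\mu+\mu_R$, normalized to have mass one. Then $DG^{\nu_0}(0)=0$. For large $R$, the matrix $D^2G^{\nu_0}(0)$ is invertible and has the same signature as $D^2G^\mu(0)$.

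If $G$ is even, use the reflection of $\mu$ through the origin in place of $\mu_R$. Then $G^{\nu_0}(p)$ is a positive multiple of $G^\mu(p)+G^\mu(-p)$. The same conclusions hold, and in addition $\nu_0$ is symmetric.

Let $h=G^{\nu_0}(0)$, and let $E^\sigma$ be the sum of the eigenspaces of $D^2G^{\nu_0}(0)$ whose eigenvalues have sign $\sigma$. By Taylor's formula there are $r,\eta>0$ such that
\begin{equation}\label{eq:taylor}
\sigma\big(G^{\nu_0}(\xi)-h\big)\ge6\eta|\xi|^2/r^2\qquad\text{for }\xi\in E^\sigma\cap B_r,\ \sigma=\pm1.
\end{equation}

Since $G$ is uniformly continuous on compact sets, there is a finitely supported probability measure $\nu$ with $|G^\nu-G^{\nu_0}|\le\eta/3$ on $B_r$. We take $\nu$ symmetric when $G$ is even. Let $\bar q$ be its mean, take $w$ from Lemma \ref{lem:lam}, and extend $w$ periodically. The distribution of $\bar q+Dw$ on $Q$ is $(1-\gamma)\nu$ plus a measure of mass $\gamma$, and the latter is supported in a ball that does not depend on $\gamma$. For small $\gamma$ we therefore have $|G_w(\bar q+\cdot)-G^\nu|\le\eta/3$ on $B_r$.

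Finally, let $\cO$ be an open ball about $\bar q$, so small that $|G_w(p+\cdot)-G_w(\bar q+\cdot)|\le\eta/3$ on $B_r$ for all $p\in\cO$. These three estimates and \eqref{eq:taylor} give \eqref{eq:saddle}. In the even case $\bar q=0$.
\end{proof}

\subsection{Realizing the average by a potential}

For $\delta>0$ and $y\in\R^d$, define
\[
V_{\delta,y}(x):=-\delta^{-1}(\cL w)(x/\delta+y).
\]

\begin{lemma}\label{lem:corrector}
Let $w$ and $\eta$ be as in Theorem \ref{thm:saddle}, and let $M<\infty$. There is $\delta>0$ with the following property. For every $y$, and every $\varphi\in C^3(\R^d)$ whose derivatives of orders one, two and three have norm at most $M$, there is $\hat\varphi\in C^2(\R^d)$ such that on all of $\R^d$,
\[
|\hat\varphi-\varphi|\le1,\qquad |D\hat\varphi|\le M+\|Dw\|_\infty+1,
\]
and
\begin{equation}\label{eq:corr}
\big|\cL\hat\varphi+G(D\hat\varphi)+V_{\delta,y}-\cL\varphi-G_w(D\varphi)\big|\le\eta/2.
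\end{equation}
\end{lemma}

\begin{proof}
The function $f(p,z):=G(p+Dw(z))-G_w(p)$ is continuous on $B_M\times(\R^d/\Z^d)$ and has mean zero in $z$. By the Stone--Weierstrass theorem, it is within $\eta/8$ of a real valued finite sum $\sum_jf_j(p)e^{2\pi i j\cdot z}$ in which the $f_j$ are polynomials. Averaging in $z$ shows that $|f_0|\le\eta/8$ on $B_M$. By \eqref{eq:irr} we can define the smooth real function
\[
\chi(p,z):=\sum_{j\ne0}\frac{f_j(p)}{2\pi^2\,j\cdot Aj}\,e^{2\pi ij\cdot z}.
\]
Then $\cL_z\chi=-\sum_{j\ne0}f_je^{2\pi ij\cdot z}$, and so $|\cL_z\chi+f|\le\eta/4$ for $p\in B_M$.

With $z=x/\delta+y$, put
\[
\hat\varphi(x):=\varphi(x)+\delta w(z)+\delta^2\chi(D\varphi(x),z).
\]
Uniformly in $x$, $y$ and $\varphi$, we have $\hat\varphi=\varphi+O(\delta)$ and
\begin{align*}
D\hat\varphi&=D\varphi+Dw(z)+O(\delta),\\
\cL\hat\varphi&=\cL\varphi-V_{\delta,y}+(\cL_z\chi)(D\varphi,z)+O(\delta).
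\end{align*}
Since $G$ is locally Lipschitz, the expression inside the absolute value in \eqref{eq:corr} equals $(\cL_z\chi+f)(D\varphi,z)+O(\delta)$. All three claims follow once $\delta$ is small enough.
\end{proof}

We record a consequence for periodic homogenization, which is not needed later. For periodic $V$ and $A=I$, the effective Hamiltonian is $\bar H(p)=\lim_{t\to\infty}u(t,0)/t$, where $u$ solves \eqref{eq:unit} with datum $p\cdot x$.

\begin{corollary}\label{cor:periodic}
Let $d\ge1$ and $A=I$. For every nonconvex $G$ that satisfies Assumption \ref{as:G}, there is a smooth periodic $V$ whose effective Hamiltonian is not quasiconvex.
\end{corollary}

\begin{proof}
Fix $p_0\in\cO$, apply Lemma \ref{lem:corrector} with $M=|p_0|+r$, and let $V=V_{\delta,0}$. For $|p|\le M$ and $\varphi(x)=p\cdot x$, comparison with the functions $\hat\varphi\pm1+t(G_w(p)\pm\eta/2)$ gives $|\bar H(p)-G_w(p)|\le\eta/2$. Take $\xi\in E^{-1}$ with $|\xi|=r$. By \eqref{eq:saddle},
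\[
\bar H(p_0\pm\xi)\le h-9\eta/2<h-3\eta/2\le\bar H(p_0).\qedhere
\]
\end{proof}

\section{The random part of the medium}\label{sec:random}

From now on $d\ge2$, so both subspaces in Theorem \ref{thm:saddle} are nontrivial. For $k\ge1$ let $\sigma_k=(-1)^k$, let $P_k$ be the orthogonal projection onto $E^{\sigma_k}$, and let $P_k^\perp=I-P_k$. Given a width $\ell\ge1$, define
\[
L_0:=\ell+1,\qquad L_k:=3k^5L_{k-1}.
\]

\begin{lemma}\label{lem:plates}
For every $\ell\ge1$ there is a smooth medium $U$, with values in $[-1,1]$ and with a mixing underlying action, that has the following property. Almost surely, for all sufficiently large $k$ there is a point $z_k$ such that $|P_kz_k|\le L_k/k^2$ and
\begin{equation}\label{eq:plate}
U(x)=\sigma_k\qquad\text{whenever }|x|\le L_k\text{ and }|P_k(x-z_k)|\le\ell.
\end{equation}
\end{lemma}

\begin{proof}
Let
\[
Z_k:=\{z:|P_kz|\le L_k/k^2,\ |P_k^\perp z|\le L_k\},
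\]
and let $\Pi_1,\Pi_2,\dots$ be independent Poisson processes on $\R^d$, where $\Pi_k$ has constant intensity $k/|Z_k|$. A \emph{plate of level $k$} is a set
\[
\{x:|P_k(x-z)|\le\ell+1,\ |P_k^\perp(x-z)|\le3L_k\},\qquad z\in\Pi_k.
\]
Put $U_0(x)=\sigma_k$ if $k$ is the highest level of a plate containing $x$, and put $U_0(x)=0$ if there is no such highest level. Set $U:=U_0*\rho$.

The field $U$ takes values in $[-1,1]$, its derivatives have deterministic bounds, and its construction commutes with translations. The action of translations on $(\Pi_k)_{k\ge1}$ is mixing. Indeed, the events that depend on finitely many levels in a bounded region form a generating algebra, and two such events are independent after a large translation.

The probability that $\Pi_k$ has no point in $Z_k$ is $e^{-k}$. If a plate of level $k$ meets $B_{2L_{k-1}}$, then its center lies in
\[
\{z:|P_kz|\le3L_{k-1},\ |P_k^\perp z|\le5L_k\}.
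\]
We have $3L_{k-1}=k^{-3}(L_k/k^2)$, and $P_k$ has rank at least one. The volume of this set is therefore at most $5^dk^{-3}|Z_k|$, and it contains a point of $\Pi_k$ with probability at most $5^dk^{-2}$.

By the Borel--Cantelli lemma, almost surely for all large $k$ there is a point $z_k\in\Pi_k\cap Z_k$, and no plate of level $k$ meets $B_{2L_{k-1}}$. Since $(L_k)$ is increasing, it follows that for large $k$ no plate of level greater than $k$ meets $B_{2L_k}$.

Fix such a $k$, let $x$ be as in \eqref{eq:plate}, and let $|x'-x|\le1$. Then
\[
|x'|\le2L_k,\qquad |P_k(x'-z_k)|\le\ell+1,\qquad |P_k^\perp(x'-z_k)|\le3L_k.
\]
Thus $x'$ lies in the plate of level $k$ centered at $z_k$, and in no plate of higher level. Hence $U_0(x')=\sigma_k$ for all such $x'$, and $U(x)=\sigma_k$.
\end{proof}

\section{Lower and upper bounds}\label{sec:bounds}

A plate of even level will give a subsolution, and a plate of odd level a supersolution. We treat both at once by carrying a sign $\sigma$. The plate is only known to be intact inside a ball, so we first show that what happens outside the ball does not matter for a time proportional to its radius.

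\begin{lemma}\label{lem:local}
For every $\Lambda>0$ there is $K<\infty$, depending only on $\Lambda$, $G$ and $A$, with the following property. Let $\sigma=\pm1$ and $L>0$. Let $\phi\in C^2(\R^d)$ and $g$ both be $\Lambda$-Lipschitz, and suppose that
\[
\sigma\cN\phi\ge\eta\ \text{ and }\ \sigma(g-\phi)\ge0\ \text{ on }B_L,\qquad \sigma\cN\phi\ge\eta-\Lambda\ \text{ on }\R^d.
\]
Then the solution of \eqref{eq:unit} with datum $g$ satisfies
\[
\sigma u(t,0)\ge\sigma\phi(0)+\eta t-3\Lambda\qquad\text{for }0\le t\le L/K.
\]
\end{lemma}

\begin{proof}
Let $K_0$ be the Lipschitz constant of $G$ on $B_{3\Lambda}$, and let $K=1+\tr A+K_0$. Define
\[
s:=\sqrt{1+|x|^2}-L+Kt,\qquad \Psi:=2\Lambda\log(1+e^s),\qquad\theta:=\frac{e^s}{1+e^s}.
\]
Then $\partial_t\Psi=2\Lambda K\theta$, $|D\Psi|\le2\Lambda\theta$, and $0\le D^2\Psi\le4\Lambda\theta I$. The function $v:=\phi+\sigma(\eta t-\Psi)$ therefore satisfies
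\[
\sigma(\cN v-\partial_tv)\ge\sigma\cN\phi-\eta+2\Lambda\theta\,(K-\tr A-K_0)=\sigma\cN\phi-\eta+2\Lambda\theta.
\]
The right side is nonnegative on $B_L$ by hypothesis. It is also nonnegative outside $B_L$, because there $\theta\ge1/2$.

At time zero, $\sigma(g-\phi)\ge-2\Lambda(|x|-L)^+\ge-\Psi$, so that $\sigma(g-v)\ge0$. The comparison principle gives $\sigma(u-v)\ge0$ at all times. If $x=0$ and $t\le L/K$, then $s\le1$ and $\Psi\le3\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $w$, $\cO$, $E^{\pm1}$, $h$, $r$ and $\eta$ from Theorem \ref{thm:saddle}.

\emph{Choice of the medium.} Let $\psi:\R\to[0,\infty)$ be smooth, even and convex, constant near zero, and equal to $|s|$ for $|s|\ge1$. Then $|\psi'|\le1$ and $\psi(s)\le1+|s|$. For $p\in\cO$, $k\ge1$ and $z\in\R^d$, consider
\begin{equation}\label{eq:ridge}
\varphi(x):=p\cdot x-\sigma_k\,r\ell\,\psi\big(|P_k(x-z)|/\ell\big).
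\end{equation}
The vector $D\varphi(x)-p$ lies in $E^{\sigma_k}$. Its length is at most $r$, and is exactly $r$ when $|P_k(x-z)|\ge\ell$. The second and third derivatives of $\varphi$ are $O(1/\ell)$, uniformly in $x,p,k,z$.

Fix $\ell\ge1$ so large that $|\cL\varphi|\le\eta/2$ for all the functions \eqref{eq:ridge}. Let $M$ bound their derivatives of orders one to three. Take $\delta$ from Lemma \ref{lem:corrector} and $U$ from Lemma \ref{lem:plates}. Let $Y$ be uniform on $\R^d/\Z^d$ and independent of the Poisson processes, and define
\[
V(x):=V_{\delta,Y}(x)-h+3\eta U(x).
\]
The action $Y\mapsto Y+x/\delta$ is ergodic, and the product of an ergodic action with a mixing one is ergodic. Hence $V$ is a smooth medium. Set $\eps_k:=k/L_k$.

\emph{The barriers.} Fix a realization for which the conclusion of Lemma \ref{lem:plates} holds. Let $p\in\cO$, let $k$ be large, and write $\sigma=\sigma_k$. Let $\varphi$ be given by \eqref{eq:ridge} with $z=z_k$, and consider
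\[
\Theta(x):=\sigma\big[G_w(D\varphi(x))-h+3\eta U(x)\big].
\]
By \eqref{eq:saddle} and \eqref{eq:plate} there are three cases.
\begin{enumerate}
\item If $|P_k(x-z_k)|\ge\ell$, then $\Theta(x)\ge5\eta-3\eta=2\eta$.
\item If $|P_k(x-z_k)|<\ell$ and $|x|\le L_k$, then $U(x)=\sigma$ and $\Theta(x)\ge-\eta+3\eta=2\eta$.
\item At all other points, $\Theta(x)\ge-\eta-3\eta=-4\eta$.
\end{enumerate}
Let $\phi:=\hat\varphi-\sigma$, where $\hat\varphi$ is given by Lemma \ref{lem:corrector} with $y=Y$. By \eqref{eq:corr} and the choice of $\ell$, we have $|\sigma\cN\phi-\Theta|\le\eta$. Therefore
\begin{equation}\label{eq:b1}
\sigma\cN\phi\ge\eta\ \text{ on }B_{L_k},\qquad\sigma\cN\phi\ge-5\eta\ \text{ on }\R^d.
\end{equation}
Since $|\hat\varphi-\varphi|\le1$, $0\le\psi(s)\le1+|s|$ and $|P_kz_k|\le L_k/k^2$, we also have
\begin{equation}\label{eq:b2}
\sigma\big(p\cdot x-\phi(x)\big)\ge0\ \text{ on }\R^d,\qquad\sigma\phi(0)\ge-r\ell-rL_k/k^2-2.
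\end{equation}

\emph{Conclusion.} Let $g$ be Lipschitz and equal to $p\cdot x$ on $B_{r_0}$, where $r_0>0$. Put
\[
\Lambda:=\max\{\Lip(g),\ M+\|Dw\|_\infty+1,\ 6\eta\},
\]
take $K$ from Lemma \ref{lem:local}, and let $t_0:=r_0/K$. These constants do not depend on $k$ or on the realization.

The datum $\eps_k^{-1}g(\eps_kx)$ is $\Lambda$-Lipschitz and equals $p\cdot x$ on $B_L$, where $L:=r_0/\eps_k$. For $k\ge r_0$ we have $L\le L_k$. By \eqref{eq:b1} and \eqref{eq:b2}, Lemma \ref{lem:local} applies to this datum. For $t<t_0$ we use it at time $t/\eps_k\le L/K$ and multiply by $\eps_k$. This gives
\[
\sigma_ku^{\eps_k}(t,0)\ge\eta t-\frac rk-\eps_k(r\ell+2+3\Lambda).
\]
Letting $k\to\infty$ proves \eqref{eq:main}. If $g$ is linear, then $r_0$ is arbitrary and \eqref{eq:main} holds for all $t>0$. The statement about even $G$ is part of Theorem \ref{thm:saddle}.
\end{proof}

\appendix

\section{Properties of Hamiltonians}\label{ap:ham}

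\begin{proof}[Proof of Lemma \ref{lem:isaacs}]
By \eqref{eq:GC},
\[
G_C^*(q)=\sup_a\sup_\xi\left[(q-a)\cdot\xi-\tfrac12|\xi|^2-C(a)\right]=F(q).
\]
Hence $\sup_q\inf_a\Phi_\xi=F^*(\xi)=G_C^{**}(\xi)$. Since $G_C$ is continuous, statements 1 and 2 are equivalent.

If $C_0:=C-|\cdot|^2/2$ is convex, then
\[
G_C(\xi)=\inf_a\left[\tfrac12|\xi+a|^2+C_0(a)\right]
\]
is a partial infimum of a jointly convex function, and so is convex. Conversely, suppose that $G_C$ is convex, so that $G_C=F^*$. Since $C=C^{**}$,
\[
C(a)=\sup_\xi\left[G_C(\xi)-\tfrac12|\xi|^2-a\cdot\xi\right]=\sup_q\left[\tfrac12|q-a|^2-F(q)\right].
\]
Subtracting $|a|^2/2$ shows that $C_0$ is a supremum of affine functions.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hessian}]
Pointwise limits of convex functions are convex. Hence some mollification $G_1$ of $G$, by a smooth compactly supported probability density, is not convex. The set
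\[
O:=\{q:D^2G_1(q)\text{ has a negative eigenvalue}\}
\]
is open and nonempty. Every positive combination of finitely many translates of $G_1$ has the form $G^\mu$. If $d=1$, it suffices to take $G^\mu=G_1(q_1+\cdot)$ with $q_1\in O$.

Let $d\ge2$. By Sard's theorem, $DG_1$ has a regular value $b$. Since $G_1$ is superlinear, $G_1(q)-b\cdot q$ has a minimizer $q_0$. The matrix $S:=D^2G_1(q_0)$ is nonnegative definite and invertible, so it is positive definite.

We claim that for some $q_1\in O$ the matrix $D^2G_1(q_1)$ is not a multiple of $S$. Otherwise $D^2G_1=\lambda S$ on $O$, for a smooth negative function $\lambda$. The symmetry of third derivatives gives
\[
(\xi\cdot D\lambda)\,S\zeta=(\zeta\cdot D\lambda)\,S\xi\qquad\text{for all }\xi,\zeta\in\R^d.
\]
Taking $\xi$ and $\zeta$ linearly independent shows that $D\lambda=0$. On a connected component of $O$, the Hessian is then a constant negative definite matrix. By continuity the closure of this component lies in $O$, so the component is both open and closed. It must be all of $\R^d$, which contradicts $q_0\notin O$. This proves the claim.

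Let $\lambda_1<\lambda_2$ be the two smallest distinct eigenvalues of $S^{-1/2}D^2G_1(q_1)S^{-1/2}$. Since $\lambda_1<0$, there is $s>0$ with $\lambda_1+s<0<\lambda_2+s$. Then $D^2G_1(q_1)+sS$ is invertible and has eigenvalues of both signs. Choose $\mu$ so that $G^\mu(p)=G_1(q_1+p)+sG_1(q_0+p)$.
\end{proof}

\section{Oscillating gradients}\label{ap:lam}

\begin{proof}[Proof of Lemma \ref{lem:lam}]
We use induction on $n$. If $n=1$, take $w=0$. Otherwise write $\nu=\theta\delta_a+(1-\theta)\nu'$, where $0<\theta<1$ and $\nu'$ has $n-1$ atoms. Let $b$ be the mean of $\nu'$, so that
\[
a-\bar q=(1-\theta)(a-b),\qquad b-\bar q=-\theta(a-b).
\]

We first find $w_0\in C_c^\infty(Q)$ with $|Dw_0|\le|a-b|+1$, and disjoint open sets $O_a,O_b\subset Q$ with
\[
|O_a|\ge(1-\gamma)\theta,\qquad|O_b|\ge(1-\gamma)(1-\theta),
\]
such that $\bar q+Dw_0$ equals $a$ on $O_a$ and $b$ on $O_b$. If $a=b$, take $w_0=0$ and split $Q$ in two.

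If $a\neq b$, consider the $1$-periodic sawtooth function with slope $1-\theta$ on $(0,\theta)$ and slope $-\theta$ on $(\theta,1)$. Let $s$ be its mollification at a small scale. Let $\zeta\in C_c^\infty(Q)$ take values in $[0,1]$ and equal one on a cube of measure close to one. Set
\[
w_0(y):=N^{-1}\zeta(y)\,s\big(N(a-b)\cdot y\big).
\]
As $N\to\infty$, the term of $Dw_0$ that involves $D\zeta$ tends to zero uniformly, and $N(a-b)\cdot y$ becomes equidistributed modulo one on the smaller cube. Thus $w_0$ has the required properties for large $N$.

Now let $w'$ be given by the induction hypothesis for $\nu'$ and $\gamma$. Choose finitely many disjoint cubes $y_j+l_jQ\subset O_b$ of total measure at least $(1-\gamma)|O_b|$, and set
\[
w(y):=w_0(y)+\sum_jl_j\,w'\big((y-y_j)/l_j\big).
\]
Then $|Dw|\le|a-b|+1+M_{\nu'}$, a bound that does not depend on $\gamma$. Moreover, $\bar q+Dw$ equals each atom $q_i$ on a set of measure at least $(1-\gamma)^3\theta_i$. Since $\gamma$ was arbitrary, this completes the induction.
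\end{proof}

\end{document}
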